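\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\title{Good reduction of the hyperelliptic locus}
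\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the stack of hyperelliptic curves of any genus $g\geq 2$ has a modular compactification which is smooth and proper over $\Z$, with projective coarse space. For $g\geq 3$, no such compactification has a relative normal crossings boundary. The construction rests on a geometric invariant theory for double covers which remains valid in characteristic $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deligne and Mumford \cite{DM} proved that the stack $\mathcal{M}_g$ of smooth curves of genus $g\geq 2$ has a compactification which is smooth and proper over $\Z$. For stacks of Galois covers of curves, admissible covers give the same conclusion away from the primes dividing the order of the group. Finding well-behaved compactifications at the remaining primes is a long-standing problem; see \cite{AR}. In this paper we solve the first case, that of the stack $\cH_g$ of hyperelliptic curves.

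The difficulty is that in characteristic $2$ a double cover is not determined by its branch divisor. A hyperelliptic curve over an arbitrary field has an equation
\begin{equation}\label{eq:hf}
y^2+hy=f,
\end{equation}
and its branch divisor is $h^2+4f=0$. When $2$ is invertible one compactifies $\cH_g$ by compactifying the space of branch divisors. Modulo $2$, however, the form $h^2+4f$ forgets $f$ entirely. One therefore has to work with the pair $(h,f)$, on which a non-reductive group of coordinate changes acts.

We get around this by observing that the unipotent part of the group admits a linear slice which is finite and flat over the quotient, and which is preserved by the diagonal torus (Lemma \ref{lem:slice}). On this slice, stability and limits can be read off from a Newton polygon in every characteristic.

\subsection{A smooth compactification}

\begin{theorem}\label{thm:main}
Let $g\geq 2$. There is an algebraic stack $\cX_g$ over $\Z$ with the following properties.
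\begin{enumerate}
\item $\cX_g$ is smooth and proper over $\Z$, with finite diagonal and geometrically irreducible fibres.
\item $\cX_g$ contains $\cH_g$ as an open substack which is dense in every fibre.
\item The coarse space of $\cX_g$ is a projective $\Z$-scheme.
\end{enumerate}
\end{theorem}

The stack $\cX_g$ parametrises double covers of twisted conics satisfying an explicit stability condition (Definition \ref{def:stable}). In characteristic $0$ it is, up to a root construction along the boundary, one of the stacks of Fedorchuk \cite{Fed}, which are built on Hassett's weighted pointed curves \cite{Has}. The new case is the prime $2$.

Earlier work at this prime took two other routes. Yamaki \cite{Yam} and Bertin--Maugeais \cite{BM} studied stable curves with a hyperelliptic involution, where degenerations occur that have no analogue in odd characteristic. Abramovich and Romagny \cite{AR} constructed proper stacks of Galois covers of degree $p$ by letting the group scheme degenerate. Neither route yields smoothness over $\Z$.

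The fibre of $\cX_g$ at $2$ contains inseparable covers, which have infinitesimal automorphisms. Thus $\cX_g$ is not Deligne--Mumford, and we do not know whether a Deligne--Mumford stack as in Theorem \ref{thm:main} exists for $g\geq 3$. We also do not treat cyclic covers of odd prime degree.

\subsection{Normal crossings}
The boundary of $\overline{\mathcal{M}}_g$ is a relative normal crossings divisor over $\Z$. This cannot be added to Theorem \ref{thm:main}.

\begin{theorem}\label{thm:nc}
Let $g\geq 2$. Then $\cH_{g,\Z_{(2)}}$ is the complement of a relative normal crossings divisor in a smooth proper stack over $\Z_{(2)}$ with finite diagonal if and only if $g=2$.
\end{theorem}

This is a short consequence of point counts due to Bergstr\"om \cite{Ber}.

\subsection{Invariants of double covers}
Igusa \cite{Igu} found finitely many integral invariants of \eqref{eq:hf} which describe curves of genus $2$ in all characteristics. We need the following generalisation, which holds in any dimension.

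\begin{theorem}\label{thm:inv}
Let $m,n\geq 1$, and let $h$ and $f$ be generic forms of degrees $m$ and $2m$ in $n+1$ variables. The ring of integral polynomials in their coefficients which are invariant under $\SL_{n+1}$ and under the substitutions $y\mapsto y+\gamma$ in \eqref{eq:hf} is a finitely generated $\Z$-algebra.
\end{theorem}

Two of our tools come from the arithmetic of hyperelliptic curves. The multiplicity of \S\ref{sec:mult}, and its use on the tree of models of $\PP^1$, are adapted from Liu's work on minimal Weierstrass equations \cite{Liu}. Removing square monomials from an equation is a familiar device in residue characteristic $2$; see for example \cite{FY}.

\subsection*{Outline of the paper}
In \S\ref{sec:covers} we construct the slice and prove Theorem \ref{thm:inv}. We define stable covers in \S\ref{sec:conics}, and prove existence and uniqueness of stable limits in \S\ref{sec:models}. Theorem \ref{thm:main} is proved in \S\ref{sec:proof}, and Theorem \ref{thm:nc} in \S\ref{sec:nc}.

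\begin{con}
The letter $k$ denotes an algebraically closed field of any characteristic. We often use the following form of the graded Nakayama lemma: a graded morphism between positively graded affine cones of finite type, over $\Z$ or over $k$, is finite if the preimage of the vertex is set-theoretically the vertex.
\end{con}

\section{Double covers and their invariants}\label{sec:covers}

\subsection{Equations}
A \emph{double cover} of an algebraic stack $Y$ is a commutative $\OO_Y$-algebra $\cA$ which is locally free of rank $2$. Its \emph{line bundle} is $L=(\cA/\OO_Y)^\vee$. A \emph{generator} is a section $y$ of $\cA\otimes L$ mapping to $1$ in the exact sequence
\[0\to L\to \cA\otimes L\to \OO_Y\to 0.\]
A generator exists if $H^1(Y,L)=0$. It satisfies \eqref{eq:hf} for unique $h\in H^0(L)$ and $f\in H^0(L^2)$, and we call $(h,f)$ an \emph{equation} of the cover. Every such pair is an equation of some cover.

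Replacing $y$ by $y-\gamma$, with $\gamma\in H^0(L)$, replaces $(h,f)$ by
\begin{equation}\label{eq:action}
\gamma\cdot(h,f)=(h+2\gamma,\ f-\gamma h-\gamma^2).
\end{equation}
A scalar automorphism $a$ of $L$ replaces it by $(ah,a^2f)$; we call this \emph{scaling}. A cover is \emph{trivial} if it has the equation $(0,0)$, that is, $y^2=0$.

Now take $Y=\PP^n$ and $L=\OO(m)$. Let $A$ be the affine space over $\Z$ of pairs $(h,f)$, and let $U$ be the additive group of forms $\gamma$ of degree $m$, acting on $A$ by \eqref{eq:action}.

\begin{definition}
An equation $(h,f)$ is \emph{normal} if no monomial occurring in $f$ is the square of a monomial. Let $N\subset A$ be the linear subspace of normal equations.
\end{definition}

\begin{lemma}\label{lem:slice}
The action map $U\times N\to A$ is finite, flat and surjective. A normal equation over $k$ defines the trivial cover only if it is zero.
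\end{lemma}

\begin{proof}
An equation of the trivial cover has the form $(2\gamma,-\gamma^2)$. If $\gamma\neq 0$, then the lexicographically leading monomial of $\gamma^2$ is a square, so this equation is not normal. This proves the second statement. It also shows that the preimage of the origin under the action map is set-theoretically the origin.

Give $h$ and $\gamma$ weight $1$, and $f$ weight $2$. The action map is then graded, so it is finite. Its source and target are affine spaces over $\Z$ of the same dimension, so it is flat and surjective.
\end{proof}

Put $B=\Z[A]^U$ and $W=\Spec B$. Scaling and the group $\SL_{n+1}$ both act on $W$.

\begin{proposition}\label{prop:W}
The ring $B$ is finitely generated over $\Z$, the map $N\to W$ is finite and surjective, and $W(k)=A(k)/U(k)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:slice}, the map $N\to[A/U]$ is finite, flat and surjective. So $[A/U]$ is the quotient of the affine scheme $N$ by a finite locally free groupoid, whose ring of invariants is $B$. By Grothendieck's theorem on such groupoids \cite[Exp.~V, Thm.~4.1]{SGA3}, the ring $\Z[N]$ is integral over $B$, and the geometric points of $W$ are the orbits. Hence $\Z[N]$ is finite over $B$, and $B$ is finitely generated by the Artin--Tate lemma.
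\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
The ring in question is $B^{\SL_{n+1}}$. It is finitely generated by Proposition \ref{prop:W} and Seshadri's theorem on invariants of reductive group schemes \cite{Ses}.
\end{proof}

We grade this ring by scaling and obtain a projective $\Z$-scheme
\[I=\Proj B^{\SL_{n+1}}.\]
We call a cover over $k$ \emph{GIT-semistable} or \emph{GIT-stable} if its point in $W(k)$ is so for the action of $\SL_{n+1}$. By \cite{Ses}, two points of $W(k)$ have the same image in $\Spec B^{\SL_{n+1}}$ exactly when their orbit closures meet. Thus every GIT-semistable cover defines a point of $I(k)$. A GIT-stable cover shares this point with no other cover, up to isomorphism and change of coordinates.

\subsection{Multiplicities}\label{sec:mult}
From now on $n=1$ and $m=g+1\geq 3$.

\begin{definition}
Let $P$ be a smooth closed point of a curve over $k$ carrying a double cover. The \emph{multiplicity} $\mu_P$ is the supremum of $\min(2\ord_P h,\ \ord_P f)$ over all local equations $(h,f)$ at $P$.
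\end{definition}

The cover is singular above $P$ if and only if $\mu_P\geq 2$. For a normal equation on $\PP^1$, write
\[h=\sum_i h_i x_1^i x_2^{m-i},\qquad f=\sum_j f_j x_1^j x_2^{2m-j},\qquad
c_j=\begin{cases}h_{j/2}^2& j\text{ even},\\ f_j& j \text{ odd}.\end{cases}\]
Normality says that $f_j=0$ for even $j$.

\begin{lemma}\label{lem:mult}
Let $(h,f)$ be a non-zero normal equation over $k$. The multiplicity at $x_1=0$ is $\min\{j:c_j\neq0\}$, and the multiplicity at $x_2=0$ is $2m-\max\{j:c_j\neq 0\}$.
\end{lemma}

\begin{proof}
By symmetry we need only treat $x_1=0$. Let $\nu=\min\{j:c_j\neq 0\}$, which equals $\min(2\ord h,\ord f)$. Suppose that a local function $\gamma$ increases this minimum. Then $2\ord\gamma\geq\nu$, since otherwise $f-\gamma h-\gamma^2$ has order $2\ord \gamma<\nu$.

If $\nu$ is odd, then $h$ and $\gamma$ have order greater than $\nu/2$. So $f-\gamma h-\gamma^2$ has order $\nu$, a contradiction.

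If $\nu$ is even, let $a\neq 0$ and $b$ be the coefficients of $x_1^{\nu/2}$ in $h$ and $\gamma$. As $f_\nu=0$, we need $a+2b=0$ and $ab+b^2=0$. These force $a=b=0$, again a contradiction.
\end{proof}

The \emph{binomial cover} of $\PP^1$ is
\[y^2+(x_1x_2)^{m/2}y=0\quad(m\text{ even}),\qquad y^2=(x_1x_2)^m\quad (m\text{ odd}).\]
It has multiplicity $m$ at both zeros of $x_1x_2$, and in every characteristic it is smooth above all other points.

\begin{corollary}\label{cor:two}
A non-trivial cover of $\PP^1_k$ with line bundle $\OO(m)$ and two points of multiplicity at least $m$ is isomorphic to the binomial cover.
\end{corollary}

\begin{proof}
Place the two points at the zeros of $x_1x_2$ and choose a normal equation. By Lemma \ref{lem:mult}, only $c_m$ is non-zero.
\end{proof}

\begin{proposition}\label{prop:git}
A cover is GIT-semistable if and only if $\mu_P\leq m$ for all $P$. It is GIT-stable if and only if $\mu_P<m$ for all $P$.
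\end{proposition}

\begin{proof}
We apply the Hilbert--Mumford criterion on $W_k$. Given a non-trivial one-parameter subgroup $\lambda$ of $\SL_2$, choose coordinates in which it is diagonal, and then a normal equation $e$ for the cover. The map $N\to W$ is finite and $\lambda$-equivariant, and only the origin maps to the vertex. So the image of $e$ in $W$ has a limit under $\lambda$, or tends to the vertex, exactly when $e$ does.

After possibly exchanging $x_1$ and $x_2$, the weights of $h_i$ and $f_j$ are positive multiples of $2i-m$ and $j-m$. The two conditions therefore say that $c_j=0$ for all $j<m$, and for all $j\leq m$, respectively. Now apply Lemma \ref{lem:mult}.
\end{proof}

\section{Double covers of twisted conics}\label{sec:conics}

The binomial cover is GIT-semistable and has infinitely many automorphisms. We shall replace it by covers of a reducible conic.

\subsection{Twisted conics}
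A \emph{twisted conic} is a twisted curve of genus $0$, in the sense of \cite{AOV}, whose geometric fibres have at most one node, with stabiliser $\mu_2$ at the node and trivial stabilisers elsewhere.

By \cite[Appendix A]{AOV}, twisted conics form a smooth algebraic stack $\mathfrak{T}$ over $\Z$. It is the square root stack of the stack of reduced conics along the divisor of singular conics. In particular it is of finite type with affine diagonal. The family
\[\cT_t:\quad x_1x_2=tz\quad\subset\ \mathcal{P}(1,1,2)\]
in the weighted projective stack defines a faithfully flat map $\Spec\Z[t]\to\mathfrak{T}$. If $t$ is a unit, then $\cT_t=\PP^1$. The curve $\cT_0$ consists of two copies of $\mathcal{P}(1,2)$ joined at $x_1=x_2=0$.

For $d\geq0$ we have $H^1(\cT_t,\OO(d))=0$. The module $H^0(\cT_t,\OO(d))$ is free on the monomials of degree $d$ not divisible by $x_1x_2$. We label these $e_{d,0},\dots,e_{d,d}$, so that
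\begin{equation}\label{eq:basis}
x_1^jx_2^{d-j}=t^{\min(j,d-j)}e_{d,j}.
\end{equation}

Let $\cD$ be the stack of twisted conics equipped with a double cover whose line bundle $L$ has degree $m$ on every fibre, and degree $m/2$ on each component of a singular fibre. A line bundle on $\cT_0$ is determined by its two degrees. Hence on $\cT_t$ we have $L\cong\OO(m)$ locally on the base, and the cover has an equation
\[h=\sum_i h_ie_{m,i},\qquad f=\sum_j f_je_{2m,j}.\]
Let $\mathbf{P}$ be the affine space over $\Z$ with coordinates $s,h_i,f_j$. Setting $t=s^2$ gives a morphism $\mathbf{P}\to\cD$.

\begin{lemma}\label{lem:D}
The stack $\cD$ is smooth and of finite type over $\Z$, with affine diagonal and geometrically irreducible fibres. The map $\mathbf{P}\to\cD$ is faithfully flat.
\end{lemma}

\begin{proof}
The pairs $(\cT,L)$ form a $\Gm$-gerbe over $\mathfrak{T}$. On this gerbe, the direct images $E_1$ and $E_2$ of $L$ and $L^2$ are vector bundles compatible with base change. Then $\cD=[(E_1\oplus E_2)/E_1]$ for the action \eqref{eq:action}. This gives everything except irreducibility, which follows from the surjectivity of $\mathbf{P}\to\cD$.
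\end{proof}

Define $\rho:\mathbf{P}\to A$ by
\begin{equation}\label{eq:rho}
\rho(s,h_i,f_j)=\bigl(s^{|2i-m|}h_i,\ s^{|2j-2m|}f_j\bigr).
\end{equation}
When $s$ is invertible, this is an equation for the same cover of $\cT_t=\PP^1$. Indeed, it is obtained by applying \eqref{eq:basis} and scaling by $s^m$. When $s=0$, only the \emph{middle coefficients} survive. These are $f_m$ and, if $m$ is even, $h_{m/2}$.

\subsection{Stable covers}

\begin{definition}\label{def:stable}
An object of $\cD(k)$ is \emph{stable} if
\begin{enumerate}
\item[(S1)] $\mu_P<m$ at every smooth point $P$ of the twisted conic, and
\item[(S2)] if there is a node, then the restriction of the cover to its residual gerbe is not trivial.
\end{enumerate}
Let $\cX_g\subset\cD$ be the substack of families with stable geometric fibres.
\end{definition}

Condition (S2) says that $f_m\neq0$ if $m$ is odd, and that $h_{m/2}^2+4f_m\neq 0$ if $m$ is even. Equivalently, $\rho(0,h_i,f_j)$ defines the binomial cover up to isomorphism.

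A hyperelliptic curve of genus $g$ over any base is a smooth double cover of a smooth conic, with line bundle of degree $g+1$ \cite{LK}. Such a cover has $\mu_P\leq1$ everywhere. So $\cH_g$ is an open substack of $\cD$ contained in $\cX_g$.

\subsection{Covers of the singular conic}\label{sec:tails}
Consider a cover of $\cT_0$ satisfying (S2). After a translation and a scaling, we may assume that its middle coefficients are
\[(h_{m/2},f_m)=(1,0)\quad (m\text{ even}),\qquad f_m=1\quad(m\text{ odd}).\]
The other coefficients form a point of $A^+\times A^-$. Here $A^+$ is the affine space of the $h_i$ with $2i>m$ and the $f_j$ with $j>m$, and $A^-$ is defined symmetrically.

The complement of the node in the component $x_2=0$ is the affine line $x_1=1$, with coordinate $z$. On this line, the coordinates of $A^+$ are the coefficients of $h(z)$ in degrees less than $m/2$ and of $f(z)$ in degrees less than $m$. Let $U^+$ be the group of substitutions
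\[z\mapsto z+a,\qquad y\mapsto y+\gamma(z),\qquad \deg\gamma<m/2.\]
It acts on $A^+$. Its elements extend to $\cT_0$, acting trivially on the other component. Rescaling $x_1$ gives positive gradings on $U^+$ and $A^+$ for which the action map is graded. We define $U^-$ in the same way.

\begin{lemma}\label{lem:tails}
\hfill
\begin{enumerate}
\item A point $(a^+,a^-)\in (A^+\times A^-)(k)$ is stable if and only if $a^+\notin U^+\cdot0$ and $a^-\notin U^-\cdot 0$.
\item The orbit maps $U^\pm\to A^\pm$ of $0$ are finite over $\Z$.
\item Over $k$, there are closed cones $N^\pm\subset A^\pm$ meeting $U^\pm\cdot 0$ only at $0$, such that the maps $U^\pm\times N^\pm\to A^\pm$ are finite and surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cover given by $0\in A^+$ has multiplicity $m$ at $z=0$. Conversely, suppose that some point of the affine line has multiplicity at least $m$, and move it to $z=0$. Some local function $\gamma$ then achieves $\ord h\geq m/2$ and $\ord f\geq m$. Terms of $\gamma$ of order at least $m/2$ preserve these inequalities, so we may take $\deg\gamma<m/2$. This moves $a^+$ to $0$.

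(2) Suppose that $(a,\gamma)\in U^+(k)$ fixes $0$. The corresponding cover is singular only above $z=0$, so $a=0$. Then $\gamma(\gamma+h)=0$, where $h$ is $0$ or $z^{m/2}$, and so $\gamma=0$. The orbit map is graded, hence finite.

(3) By (2), the orbit $U^+\cdot0$ is a closed cone of dimension $r=\dim U^+$. Choose $r$ homogeneous polynomials on $A^+$ whose only common zero on this cone is $0$, and let $N^+$ be their zero locus. The preimage of $0$ under the graded map $U^+\times N^+\to A^+$ is then set-theoretically the origin, so this map is finite. It is surjective because its source has dimension at least $\dim A^+$.
\end{proof}

\section{Stable models}\label{sec:models}

\emph{In this section $K$ is an algebraically closed, spherically complete field with a valuation $v$ onto $\mathbb{R}$. Its valuation ring is $R$ and its residue field is $k$.} Every discretely valued field embeds in such a field.

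\subsection{A concave function}
Fix a volume form on $H^0(\PP^1_K,\OO(1))$. Let $\mathfrak{B}$ be the set of $R$-lattices in this space spanned by a basis of volume $1$. Its elements correspond to the smooth models of $\PP^1_K$, and also to the closed discs of positive radius in $K$.

The set $\mathfrak{B}$ is a real tree. The directions at a point $\Lambda$ correspond to the $k$-points of the associated model. A basis $(x_1,x_2)$ of volume $1$ determines an \emph{apartment}
\[\Lambda_r=R\,b^{-1}x_1+R\,b\,x_2,\qquad r=v(b)\in\mathbb{R}.\]
As $r$ increases, this leaves $\Lambda_0$ in the direction $x_1=0$.

Every interval in $\mathfrak{B}$ lies in an apartment. For compact intervals this is the theory of elementary divisors. In general it holds because any decreasing chain of discs in $K$ has a common point.

Fix a non-trivial double cover of $\PP^1_K$ with line bundle $\OO(m)$. Expanding an equation in a basis of $\Lambda$, set
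\[v_\Lambda(h,f)=\min_{i,j}\bigl(2v(h_i),v(f_j)\bigr),\qquad
\varphi(\Lambda)=\sup_{\gamma\in U(K)}v_\Lambda\bigl(\gamma\cdot(h,f)\bigr).\]
Scaling changes $\varphi$ by a constant. Let $\Sigma\subset\mathfrak{B}$ be the set where $\varphi$ attains its maximum; it may be empty.

Suppose that $(h,f)$ and $(h',f')=\gamma\cdot(h,f)$ are both integral at $\Lambda$. Then $\gamma^2+h\gamma=f-f'$, so $\gamma$ is integral too. It follows that if an equation is integral at $\Lambda$ and reduces to a non-trivial cover over $k$, then $\varphi(\Lambda)=0$. The reduced cover is then independent of the equation, up to isomorphism. We call it the \emph{reduction at $\Lambda$}, allowing a preliminary scaling.

\begin{lemma}\label{lem:phi}
The reduction exists at every $\Lambda$. If $(h,f)$ is normal with respect to $(x_1,x_2)$, then
\begin{equation}\label{eq:newton}
\varphi(\Lambda_r)=\min_j\bigl(v(c_j)+2(j-m)r\bigr).
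\end{equation}
In particular $\varphi$ is concave and piecewise linear on every apartment. Its slope at $\Lambda$ in the direction $P$ is $2(\mu_P-m)$, where $\mu_P$ is the multiplicity of the reduction at $\Lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:slice}, a normal equation exists for any basis. It remains normal in the basis $(b^{-1}x_1,bx_2)$, where $c_j$ becomes $b^{2j-2m}c_j$. Scale it so that $v_{\Lambda_r}(h,f)=0$. Its reduction is a non-zero normal equation, and so defines a non-trivial cover by Lemma \ref{lem:slice}. This proves the first statement and \eqref{eq:newton}.

The right derivative of \eqref{eq:newton} is $2(j-m)$, where $j$ is the least index attaining the minimum. By Lemma \ref{lem:mult}, this index is the multiplicity of the reduction at $x_1=0$.
\end{proof}

\begin{lemma}\label{lem:sigma}
The cover over $K$ is stable if and only if $\Sigma$ is a non-empty compact interval, possibly a single point.
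\end{lemma}

\begin{proof}
Suppose that $\Sigma$ is non-empty and that $\mu_P\geq m$ for some $P\in\PP^1(K)$. Choose a basis with $\Lambda_0\in\Sigma$ and $P=\{x_1=0\}$. By Lemma \ref{lem:mult} we have $c_j=0$ for $j<m$. So \eqref{eq:newton} is non-decreasing, and $\Sigma$ is unbounded.

Conversely, suppose that the cover is stable. By Lemma \ref{lem:mult} and \eqref{eq:newton}, the function $\varphi$ tends to $-\infty$ at both ends of every apartment. By Corollary \ref{cor:two} and Lemma \ref{lem:phi}, each point of $\mathfrak{B}$ has at most one direction of positive slope, and at most two directions of non-negative slope.

Fix $\Lambda$. The points $\Lambda'$ for which $\varphi$ is strictly increasing on $[\Lambda,\Lambda']$ therefore form an interval. This interval lies in an apartment, so it is compact. At its far endpoint no slope is positive, and by concavity this endpoint lies in $\Sigma$.

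Finally, $\Sigma$ is convex and has no branch points, so it is an interval. It lies in an apartment and is therefore compact.
\end{proof}

\subsection{Existence and uniqueness}
Every twisted conic over $R$ is isomorphic to some $\cT_t$, because fppf covers of $\Spec R$ have sections. Thus every object of $\cD(R)$ comes from a point $e=(s,h_i,f_j)$ of $\mathbf{P}(R)$. If $s\neq0$, we compute $\varphi$ using the equation $\rho(e)$ of the generic fibre.

\begin{lemma}\label{lem:model}
Let $e\in\mathbf{P}(R)$ have $s\neq 0$ and stable special fibre. Then the generic cover is non-trivial, $\max\varphi=0$, and
\[\Sigma=\{\Lambda_r:|r|\leq v(s)\}.\]
\end{lemma}

\begin{proof}
If $s$ is a unit, the special fibre is the reduction at $\Lambda_0$. All slopes there are negative by (S1), and the result follows from concavity.

Suppose that $\sigma=v(s)>0$. By \eqref{eq:rho}, the equation $\rho(e)$ is integral at $\Lambda_r$ for $|r|\leq\sigma$. Its reductions are as follows.
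\begin{itemize}
\item For $|r|<\sigma$ only the middle coefficients survive. By (S2), the reduction is the binomial cover.
\item For $r=-\sigma$ the coefficients $h_i$ with $2i\geq m$ and $f_j$ with $j\geq m$ survive. Away from the point $x_1=0$, the reduction is the special fibre of $e$ over the affine line $\{x_1\neq0\}\subset\cT_0$.
\item For $r=\sigma$ the same holds with $x_1$ and $x_2$ exchanged.
\end{itemize}
All these reductions are non-trivial. So the generic cover is non-trivial, and $\varphi=0$ on the interval $|r|\leq\sigma$. Every direction leaving this interval has multiplicity less than $m$. At the endpoints this is (S1), and at interior points the multiplicity is at most $1$. We conclude by Lemma \ref{lem:phi} and concavity.
\end{proof}

\begin{proposition}\label{prop:exist}
Every stable cover of $\PP^1_K$ extends to an object of $\cD(R)$ with stable special fibre.
\end{proposition}

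\begin{proof}
By Lemma \ref{lem:sigma}, we may choose a basis for which $\Sigma=\{\Lambda_r:|r|\leq\sigma\}$. Take a normal equation, scaled so that $\max\varphi=0$, and choose $s\in R$ with $v(s)=\sigma$.

By \eqref{eq:newton} we have $v(c_j)\geq 2|j-m|\sigma$ for all $j$. So the equation is $\rho(e)$ for some $e\in\mathbf{P}(R)$ with first coordinate $s$. If $\sigma=0$, all slopes at $\Lambda_0$ are negative, and the special fibre is stable.

If $\sigma>0$, then $\varphi$ is constant on $\Sigma$, so $c_m$ is a unit and (S2) holds. The reductions at the endpoints are described as in the proof of Lemma \ref{lem:model}. All slopes leaving $\Sigma$ are negative, which gives (S1).
\end{proof}

\begin{proposition}\label{prop:unique}
Consider two objects of $\cD(R)$ with stable special fibres, whose conics are generically smooth. Every isomorphism of their generic fibres extends over $R$.
\end{proposition}

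\begin{proof}
Represent the two objects on $\cT_t$ and $\cT_{t'}$. The isomorphism is given by a linear substitution $u$ of determinant $1$, a scaling by some $a\in K^\times$, and a translation by some $\gamma$.

The substitution $u$ identifies the two intervals $\Sigma$. By Lemma \ref{lem:model} we have $v(t)=v(t')$, so after rescaling $z$ we may assume that $t=t'$. After possibly exchanging $x_1$ and $x_2$, we may also assume that $u$ preserves both lattices $\Lambda_{\pm v(s)}$. This means that
\[u(x_1)=\alpha x_1+t\beta x_2,\qquad u(x_2)=t\beta'x_1+\alpha'x_2\]
with $\alpha,\alpha',\beta,\beta'\in R$. Since $z=x_1x_2/t$, we obtain
\[u(z)=\alpha\beta'x_1^2+(\alpha\alpha'+t^2\beta\beta')z+\alpha'\beta x_2^2.\]
The same applies to $u^{-1}$. Hence $u$ is an automorphism of the graded ring
\[R[x_1,x_2,z]/(x_1x_2-tz),\]
and we may assume that $u=1$.

Both equations have $\max\varphi=0$, so $a$ is a unit, and we may assume that $a=1$. Then $\gamma^2+h\gamma=f-f'$ is integral. If $\gamma$ were not integral, a primitive multiple of it would reduce to a non-zero element of square zero. This is impossible, since the graded ring above has reduced special fibre.
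\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Smoothness and properness}

\begin{lemma}\label{lem:open}
The substack $\cX_g\subset\cD$ is open.
\end{lemma}

\begin{proof}
The stable locus in $\mathbf{P}$ is constructible by Chevalley's theorem. It therefore suffices to show that if $e\in\mathbf{P}(R)$ has stable special fibre, with $R$ as in \S\ref{sec:models}, then it has stable generic fibre. For $s\neq0$ this follows from Lemmas \ref{lem:model} and \ref{lem:sigma}.

For $s=0$, condition (S2) passes to the generic fibre, and we can normalise the middle coefficients over $R$ as in \S\ref{sec:tails}. The unstable locus in $A^+\times A^-$ is closed by Lemma \ref{lem:tails}(1) and (2).
\end{proof}

By Lemmas \ref{lem:D} and \ref{lem:open}, the stack $\cX_g$ is smooth and of finite type over $\Z$, with affine diagonal. Hyperelliptic curves of genus $g$ exist in every characteristic. So the fibres of $\cX_g$ are non-empty and geometrically irreducible, and $\cH_g$ is dense in each of them.

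We now apply the valuative criteria for algebraic stacks \cite{Stacks}. As $\cH_g$ is dense, we need only consider discrete valuation rings whose generic point maps to $\cH_g$. Embed such a ring in a valuation ring $R$ as in \S\ref{sec:models}.

By Proposition \ref{prop:unique}, isomorphisms of generic fibres extend over $R$. Since the diagonal is affine, they extend uniquely over the original ring. Hence $\cX_g$ is separated. Its diagonal is then proper and affine, so it is finite.

The existence part of the criterion allows arbitrary extensions of valuation rings. It therefore holds by Proposition \ref{prop:exist}, and $\cX_g$ is proper. This proves (1) and (2).

\subsection{Projectivity}
Let $X$ be the coarse space of $\cX_g$. It is a proper algebraic space over $\Z$ by \cite{KM}. Let $\delta\subset\cX_g$ be the Cartier divisor $t=0$, and let $\mathbf{P}^s\subset\mathbf{P}$ be the stable locus.

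\begin{lemma}\label{lem:pi}
There is a morphism $\pi:X\to I$ such that each non-empty geometric fibre is, as a set, either a point or the image of $\delta_k$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:git}, the map $\rho$ sends points of $\mathbf{P}^s$ with $s\neq0$ to GIT-stable covers. It sends points with $s=0$ to the binomial cover, which is GIT-semistable but not GIT-stable. We thus obtain a morphism $\mathbf{P}^s\to I$.

Its two pullbacks to $\mathbf{P}^s\times_{\cX_g}\mathbf{P}^s$ agree where $s\neq0$. This locus is schematically dense, by flatness. As $I$ is separated, the morphism descends to $\cX_g$, and hence to $X$. The description of the fibres follows because a GIT-stable cover is determined by its point of $I$.
\end{proof}

Some positive power of $\OO(-\delta)$ descends to a line bundle $M$ on $X$.

\begin{lemma}\label{lem:ample}
The line bundle $M$ is ample on the image of $\delta_k$ in $X_k$.
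\end{lemma}

\begin{proof}
Let $N^\pm$ be as in Lemma \ref{lem:tails}(3), and put $\mathcal{N}^\pm=[(N^\pm\smallsetminus0)/\Gm]$. The two copies of $\Gm$ act by rescaling $x_1$ and $x_2$. By Lemma \ref{lem:tails}(1), we obtain a morphism
\[\mathcal{N}^+\times\mathcal{N}^-\to\delta_k.\]

Isomorphisms between the covers given by points of $A^+\times A^-$ are generated by $U^+\times U^-$, the torus $\Gm^2$, and a finite group. This finite group accounts for exchanging the components and for the involution of the cover over the node. By Lemma \ref{lem:tails}(3), our morphism is therefore surjective with finite fibres on geometric points. Both sides are proper, so it induces a finite surjection of coarse spaces.

Substituting $\lambda_1x_1$ and $\lambda_2x_2$ for $x_1$ and $x_2$ multiplies a coordinate of weight $w$ on $A^+$ by $\lambda_1^w$, and one on $A^-$ by $\lambda_2^w$. It multiplies $t$ by $(\lambda_1\lambda_2)^{-1}$. So $\OO(-\delta)$ pulls back to $\OO(1,1)$, a power of which is ample on the coarse space of $\mathcal{N}^+\times\mathcal{N}^-$. Ampleness descends along finite surjections of proper algebraic spaces, and the lemma follows.
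\end{proof}

By Lemmas \ref{lem:pi} and \ref{lem:ample}, the line bundle $M$ is ample on every fibre of the proper morphism $\pi$. It is therefore relatively ample. Since $I$ is projective over $\Z$, so is $X$. This proves (3) and completes the proof of Theorem \ref{thm:main}. \qed

\section{Normal crossings compactifications}\label{sec:nc}

For a curve $C$ over $\F_q$, write $a(C)=q+1-\#C(\F_q)$. Set
\[S_g(q)=\sum_{C}\frac{a(C)^6}{\#\Aut_{\F_q}(C)},\]
where the sum runs over the isomorphism classes in $\cH_g(\F_q)$. We use the following computation.

\begin{theorem}[Bergstr\"om \cite{Ber}]\label{thm:ber}
For each $g\geq2$ there is a polynomial $P_g$ such that $S_g(q)=P_g(q)$ for all odd $q$. For even $q$ one has
\[S_g(q)=P_g(q)+15\left(\binom{g+1}{4}-q\binom{g}{4}\right).\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
For $g=2$ we have $\cH_2=\mathcal{M}_2$, and $\overline{\mathcal{M}}_2$ has the required properties \cite{DM}.

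Let $g\geq3$. Let $V$ be the first $3$-adic cohomology of the universal curve over $\cH_{g,\Z[1/3]}$, and put $F=V^{\otimes 6}$. Consider the virtual Galois representation
\[E=\sum_i(-1)^i\bigl[H^i_c(\cH_{g,\overline{\Q}},F)\bigr].\]
By generic base change, the trace formula and Theorem \ref{thm:ber}, geometric Frobenius at $p$ has trace $P_g(p)$ on $E$ for all but finitely many $p$. By Chebotarev's theorem, $E$ has the same character as $P_g([\Q_3(-1)])$.

Suppose that $j:\cH_{g,\Z_{(2)}}\to\mathcal{Y}$ is a compactification as in the statement. The generic points of the boundary have characteristic $0$, so $F$ is tamely ramified along it. Applying \cite[Exp.~XIII, 2.1.11]{SGA7} on smooth charts of $\mathcal{Y}$, we find that $j_!F$ has no vanishing cycles. Proper base change for stacks \cite{Ols} now gives isomorphisms
\[H^i_c(\cH_{g,\overline{\F}_2},F)\cong H^i_c(\cH_{g,\overline{\Q}},F),\]
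equivariant for a decomposition group at $2$.

Hence $S_g(q)=P_g(q)$ for every power $q$ of $2$. This contradicts Theorem \ref{thm:ber}, as the correction term there is a non-zero polynomial in $q$ when $g\geq 3$.
\end{proof}

\end{document}
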